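\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\De}{\Delta}
\newcommand{\om}{\omega}

\begin{document}

\title{Maximal Waring Rank and Signatures in Many Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 11E76, 14N07, 15A69}

\begin{abstract}
Let $N$ be the dimension of the space of forms of degree $d$ in $n$ variables. Most forms require at least $N/n$ $d$-th powers of linear forms. We show that, for fixed $n$, no real or complex form requires more than $N/n+O(d^{4\sqrt n})$. The main term has order $d^{n-1}$, so the error is $N^{O(1/\sqrt n)}$. Over the reals, the bound can be met with half of the coefficients positive and half negative. It follows that, when $n\ge 18$ and $d$ is large and even, the Law of Inertia fails for almost every sum of $d$-th powers.
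\end{abstract}
\maketitle

\section{Introduction and Overview}

Write $F_{n,d}$ for the space of real forms of degree $d$ in $n$ variables, and put $N=\binom{n+d-1}{d}=\dim F_{n,d}$. Every $p\in F_{n,d}$ has a {\it representation}
\begin{equation}\label{E:rep}
p=\sum_{j=1}^r\la_j\ell_j^d,\qquad 0\ne\la_j\in\R,
\end{equation}
with pairwise non-proportional real linear forms $\ell_j$. The least possible $r$ is the {\it length}, or real {\it Waring rank}, of $p$. The rank of a complex form is defined in the same way over $\mathbb C$. For even $d$ we follow Reznick \cite{R2} and say that \eqref{E:rep} has {\it badge} $(a,b)$ if $a$ coefficients are positive and $b$ are negative. A {\it signature} of $p$ is a badge which is minimal in the componentwise order.

For $n=2$ and $d=2s$, it is shown in \cite[Thm.~3.1]{R2} that the signatures which occur are $(s+1,0)$, $(0,s+1)$ and the pairs in $[0,s]^2$. The same paper shows that binary quartics have only one signature, as quadratic forms do, and that some binary sextics have two. We are interested here in the corresponding questions in many variables. How many terms of each sign are enough for {\it every} form?

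Even with the signs ignored, this is Waring's problem for forms. The linear forms in \eqref{E:rep} carry $rn$ constants, so all forms outside a hypersurface have rank at least $N/n$. Alexander and Hirschowitz \cite{AH} proved that a general complex form of degree $d\ge5$ has rank exactly $\lceil N/n\rceil$, the {\it generic rank}. Special forms can need more. Over $\R$ this can even happen on open sets; a length which is taken on an open set is called {\it typical} \cite{BBO}. Blekherman and Teitler \cite{BT} proved that the maximal rank, real or complex, is at most twice the generic rank. As far as we know, this is the best published bound for large fixed $n$ and $d\to\infty$. The factor $2$ is asymptotically correct for binary forms, where $d$ is even a typical length \cite{B}. For complex ternary forms the correct factor is $3/2$ \cite{DP}. In a closely related problem, Buczy\'nski and Micha{\l}ek \cite{BM} recently showed that the maximal rank of $n\times n\times n$ tensors is $n^2/3+O(n^{3/2})$.

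Our main result is that, in many variables, the count of constants is correct for all forms up to an error which is a very small power of $N$. Throughout, $n$ is fixed, and implied constants depend only on $n$.

\begin{theorem}\label{T:main}
For every $d\ge1$ there is an integer
\begin{equation*}
k\le \frac N{2n}+O\bigl(d^{4\sqrt n}\bigr)
\end{equation*}
with the following properties.
\begin{enumerate}
\item Every $p\in F_{n,d}$ can be written as $\sum_{j=1}^k\ell_j^d-\sum_{j=1}^k\bar\ell_j^{\,d}$, with real linear forms $\ell_j,\bar\ell_j$, some of which may be zero.
\item Every complex form of degree $d$ in $n$ variables is a sum of at most $2k$ $d$-th powers of linear forms.
\end{enumerate}
\end{theorem}

Since $N$ has order $d^{n-1}$, the error term is smaller than the main term when $n\ge18$. As stated, the theorem gives no information for smaller $n$. For any $\delta>0$, the error is $O(N^\delta)$ once $n$ is large enough. In particular, the polynomial $N/n$ in $d$ predicts the maximal rank correctly in all but its last $4\sqrt n+1$ coefficients.

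\begin{corollary}\label{C:rank}
The maximal complex rank, the maximal real length, and every typical real length of forms of degree $d$ in $n$ variables are all equal to $N/n+O(d^{4\sqrt n})$.
\end{corollary}

For even $d$, let $Q_{n,d}$ be the cone of sums of $d$-th powers of real linear forms. It has non-empty interior \cite{R1}. Reznick asked in \cite[\S5]{R2} whether multiple signatures can occur throughout a neighborhood. In many variables they occur almost everywhere in this cone.

\begin{corollary}\label{C:sig}
Let $n\ge18$, let $d$ be even and sufficiently large, and let $p\in F_{n,d}$ lie outside a certain hypersurface. Then $p$ has a signature both of whose entries are $N/(2n)+O(d^{4\sqrt n})$. If $p\in Q_{n,d}$, then $p$ has at least two signatures.
\end{corollary}

The proof starts from a representation of zero. For example, by perturbing the terms of
\begin{equation*}
(x+y)^2+(x-y)^2-2x^2-2y^2=0
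\end{equation*}
we can obtain every small binary quadratic form, and hence, after scaling, every binary quadratic form. Regular decompositions of zero of this kind are also used in \cite{BM}. The difficulty is to find one in which hardly any constants are wasted. Our source of such identities is the following observation. If each of $t$ forms, in separate sets of variables, has two representations, then the product has two representations, and their difference is a representation of zero. When $t$ is large, this representation has very few deformations compared to its size.

Section two translates the problem into the language of lattice points and collects the tools we need. In section three we construct real forms with two shortest representations, and show that the two can be moved almost independently. In section four we multiply them together and solve the problem for suitable products of simplices (Theorem \ref{T:product}). In section five we cut the simplex of monomials into $O(d^{2\sqrt n+3})$ such products and prove the results above. Section six lists some open problems.

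\section{Tools from the literature}

Let $A$ be a finite subset of $\Z^c$. We call $c$ the {\it dimension} of $A$ and put $V_A=\R^A$. A {\it point} for $A$ is a vector $z\in\R^c$ with positive coordinates, and we set
\begin{equation*}
v(z)=(z^\al)_{\al\in A},\qquad T_z=\operatorname{span}\{v(z),\partial_1v(z),\dots,\partial_cv(z)\}.
\end{equation*}
The vectors $v(z)$ span $V_A$. For a finite set $Z$ of points, let $S(Z)$ be the span of the $v(z)$ with $z\in Z$, and let $T(Z)=\sum_{z\in Z}T_z$. {\it General} points are points which avoid a proper algebraic condition.

A family of points $z_j$ with real {\it weights} $\la_j$ has {\it sum} $\sum_j\la_jv(z_j)$. The family is {\it regular} if the differential of the sum, with respect to all the $\la_j$ and $z_j$, is onto $V_A$. The $j$-th member contributes $T_{z_j}$ to the image of this differential if $\la_j\ne0$, and $\R v(z_j)$ if $\la_j=0$. A set $Z$ is {\it perfect} if $(c+1)|Z|=|A|$ and $T(Z)=V_A$. At a perfect set with non-zero weights, the sum is a local diffeomorphism.

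\begin{definition}
Let $\be(A)$ be the least $k$ for which there is a regular family with sum zero that has at most $k$ non-negative weights and at most $k$ non-positive weights. We say that $A$ has a {\it twin} if there are perfect sets $Z,Z'$, with $S(Z)\ne S(Z')$, which carry non-zero weights with equal sums.
\end{definition}

Taking all weights zero shows that $\be(A)\le|A|$. None of these notions is affected by an affine automorphism of $\Z^c$, which amounts to a monomial change of variables and a positive rescaling of the weights. For a product we have $V_{W\times X}=V_W\otimes V_X$ and $v(w,z)=v(w)\otimes v(z)$. Hence, if $Z$ is perfect for $X$,
\begin{equation}\label{E:sheet}
T(\{w\}\times Z)=T_w\otimes S(Z)+v(w)\otimes V_X.
\end{equation}

For an interval $I$ of integers, define the {\it simplex}
\begin{equation*}
\De_j(I)=\{u\in I^j:u_1\le\dots\le u_j\},\qquad |\De_j(I)|=\binom{|I|+j-1}{j}.
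\end{equation*}
Passing to successive differences identifies $\De_j(I)$ with the set of monomials of degree at most $|I|-1$ in $j$ variables. Factors with $j=0$ will be omitted from products. We put $\De=\De_{n-1}([0,d])$.

\begin{lemma}\label{L:zero}
Statements (1) and (2) of Theorem \ref{T:main} hold with $k=\be(\De)$.
\end{lemma}

\begin{proof}
Identify $V_\De$ with $F_{n,d}$ so that $v(z)=(x_0+z_1x_1+\dots+z_{n-1}x_{n-1})^d$. Take a family as in the definition of $\be(\De)$. By the implicit function theorem, every sufficiently small form is the sum of a nearby family. Such a family has at most $k$ positive and at most $k$ negative weights, and scaling gives (1). The family has at most $2k$ members, and its differential is still onto over $\mathbb C$. This gives (2).
\end{proof}

The one deep result we use is the non-defectivity of Segre--Veronese varieties. It is due to Alexander and Hirschowitz for one factor, to Galuppi and Oneto for two, and to Abo, Brambilla, Galuppi and Oneto in general. We need it only when all degrees are at least five.

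\begin{theorem}[\cite{AH,GO,ABGO}]\label{T:AH}
Let $W$ have dimension $c$ and be a product of simplices $\De_j(I)$ with $|I|\ge6$. If $Z$ is a general set of $q$ points, then $\dim T(Z)=\min\{q(c+1),|W|\}$.
\end{theorem}

Thus $W$ has perfect sets if $c+1$ divides $|W|$. Since the vectors $v(w)$ span $V_W$, it also follows that for general $w_1,\dots,w_K$ and $q\le K$,
\begin{equation}\label{E:mixed}
\sum_{a\le q}T_{w_a}+\sum_{q<a\le K}\R v(w_a)=V_W\qquad\text{whenever } K+qc\ge|W|.
\end{equation}

A {\it cut} of $A$ is a partition $A=A'\cup A''$ by a hyperplane which misses $A$. A {\it dissection} is a partition obtained by repeated cuts. The next lemma is a version of the toric degeneration argument familiar from the study of secant varieties; compare \cite{D}.

\begin{lemma}\label{L:cut}
Suppose $A$ is dissected into $A_1,\dots,A_s$.
\begin{enumerate}
\item We have $\be(A)\le\sum_i\be(A_i)$.
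\item If every $A_i$ has a perfect set, then so does $A$. If, in addition, some $A_i$ has a twin, then so does $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to treat one cut. Let $\ell$ be an affine function which is negative on $A'$ and positive on $A''$. Given a family for $A'$ and a family for $A''$, rescale the points and weights of the second so that each $\la z^\al$ is multiplied by $\tau^{\ell(\al)}$, where $\tau>0$. Take the sum of the union in $V_A$, and divide each coordinate $\al\in A''$ by $\tau^{\ell(\al)}$. The resulting map $\sigma_\tau$ of the two original families has coordinates
\begin{equation*}
\sum\la'z'^\al+\tau^{\ell(\al)}\sum\la''z''^\al\quad(\al\in A'),\qquad
\tau^{-\ell(\al)}\sum\la'z'^\al+\sum\la''z''^\al\quad(\al\in A'').
\end{equation*}
As $\tau\to\infty$, it converges locally in $C^1$ to the product of the sum maps of $A'$ and $A''$.

A regular zero of the limit therefore gives a nearby regular zero of $\sigma_\tau$. A small perturbation increases neither the number of non-negative weights nor the number of non-positive weights, and (1) follows. In the same way, two perfect sets combine to a perfect set.

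Finally, let $Z,Z'$ be a twin for $A'$, and let $Z''$ be perfect for $A''$, with weights $1$. The limit map is a local diffeomorphism at $(Z',Z'')$, where it has the same value as at $(Z,Z'')$. So for large $\tau$, some family near $(Z',Z'')$ has the same image under $\sigma_\tau$ as $(Z,Z'')$. Both give perfect sets for $A$. Together their vectors $v(z)$ span a space of dimension greater than $|Z|+|Z''|$, because this is true in the limit. Hence they form a twin.
\end{proof}

To avoid questions of divisibility, we fix
\begin{equation*}
M_0=n!\,(4n)!,\qquad M=2M_0.
\end{equation*}
A simplex $\De_j(I)$ with $1\le j<n$ is {\it admissible} if $M_0$ divides $|I|$, and {\it short} if $|I|=M$. The size of an admissible simplex is divisible by $(4n)!$. Hence every product of admissible simplices of total dimension less than $n$ has perfect sets.

\section{Twins}

Our first twin comes from the classical fact that a general point in the span of an elliptic normal curve of even degree has two shortest representations; see \cite{CC}. We complete it to a perfect set by the Horace method.

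\begin{lemma}\label{L:ell}
If $|I|=|I'|=M_0$, then $\De_1(I)\times\De_1(I')$ has a twin.
\end{lemma}

\begin{proof}
Put $a=M_0-1$. The linear functionals on $V$ are the forms of bidegree $(a,a)$ on $\mathbb P^1\times\mathbb P^1$, and those which annihilate $T(Z)$ are the forms singular on $Z$. Fix a smooth real curve $E$ of bidegree $(2,2)$ which has real points. It has genus one, and $\mathcal L=\mathcal O(a,a)|_E$ has degree $4a$. Every section of $\mathcal L$ is the restriction of a form.

Let $Z_1$ be a general set of $(a+1)^2/3-2a$ points. By Theorem \ref{T:AH}, the forms of bidegree $(a-2,a-2)$ which are singular on $Z_1$ make up a space $U$ of dimension $2a$. No non-zero form of bidegree $(a-4,a-4)$ is singular on $Z_1$, since $(a-3)^2\le3|Z_1|$. Hence $U$ restricts injectively to $E$.

The $4a$-tuples on $E$ which form a divisor of $\mathcal L$ are parametrized by $E^{4a-1}$. Take a general real one and split it into halves $Y$ and $Y'$. Each half is a general $2a$-tuple on $E$. After a real projective change in each factor, we may assume that all our points have positive coordinates.

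A form singular on $Y\cup Z_1$ vanishes on $E$, because the divisor $2Y$ has degree $4a$ and is not a divisor of $\mathcal L$. Its quotient by the equation of $E$ lies in $U$ and vanishes on $Y$, so it is zero. Thus $Y\cup Z_1$ is perfect, and likewise so is $Y'\cup Z_1$.

By Riemann--Roch, the $4a$ vectors $v(y)$, $y\in Y\cup Y'$, satisfy exactly one linear relation, and all its coefficients are non-zero. It gives weights on $Y$ and $Y'$ with equal sums; we put weight $1$ on $Z_1$. Finally, $S(Y')$ lies in $T(Y)$ but not in $S(Y)$, while $S(Y\cup Z_1)\cap T(Y)=S(Y)$. So the two spans differ.
\end{proof}

We shall need twins with an additional property.

\begin{definition}
A set $X$ is {\it pliant} if there are sets of points $Z_0,Z_0',Z_1$, with $Z_1$ disjoint from the other two, such that
\begin{enumerate}
\item[(a)] $Z_0\cup Z_1$ and $Z_0'\cup Z_1$ are perfect;
\item[(b)] $Z_0$ and $Z_0'$ carry non-zero weights with equal sums;
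\item[(c)] $T(Z_0)+T(Z_0')+T(Z_1\setminus\{z\})=V_X$ for every $z\in Z_1$.
\end{enumerate}
We call $T(Z_0)$ the {\it seed} of $X$.
\end{definition}

\begin{lemma}\label{L:sheets}
Let $X$ have dimension $c\ge2$ and have a twin. Let $W$ be a product of admissible simplices, of dimension $j\ge1$, where $j+c<n$. Put $q=|W|/(j+c+1)$.
\begin{enumerate}
\item The set $W\times X$ has a twin.
\item If $q\ge2|X|$, then $W\times X$ is pliant, with a seed of dimension at most $2n|X|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y,Y'$ be the twin, and put $r=|Y|=|X|/(c+1)$ and $K=q(c+1)$, so that $K+qj=|W|$. Fix $J$ with $1\le J\le q$. Take general points $w_1,\dots,w_K$ for $W$ and general $r$-tuples $Y_{J+1},\dots,Y_K$ for $X$; these tuples are perfect. Set
\begin{gather*}
Z_0=\{w_1,\dots,w_J\}\times Y,\qquad Z_0'=\{w_1,\dots,w_J\}\times Y',\\
Z_1=\bigcup_{a>J}\{w_a\}\times Y_a.
\end{gather*}
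Then (b) holds. To prove (a), write $Y_a=Y$ for $a\le J$. By \eqref{E:sheet}, we must show that
\begin{equation}\label{E:fill}
\sum_{a=1}^K\bigl(T_{w_a}\otimes S(Y_a)+v(w_a)\otimes V_X\bigr)=V_W\otimes V_X.
\end{equation}
This is a Zariski open condition on the $w_a$ and the $Y_a$ with $a>J$. It is therefore enough to verify it for one choice of the $Y_a$, perfect or not.

Enlarge $Y$ to a set $\Lambda$ of $|X|$ points whose vectors form a basis of $V_X$. Split $\Lambda$ into $c+1$ classes of size $r$, one of which is $Y$, and let each class occur $q$ times among $Y_1,\dots,Y_K$. The left side of \eqref{E:fill} is now a direct sum over $y\in\Lambda$. The coefficient space of $v(y)$ is spanned by all the $v(w_a)$ and $q$ of the $T_{w_a}$, so it is $V_W$ by \eqref{E:mixed}. Hence $Z_0\cup Z_1$ is perfect, and by symmetry so is $Z_0'\cup Z_1$.

For (1), take $J=1$ and put weight $1$ on $Z_1$. The spans differ because $S(Z_0')$ lies in $T(Z_0)$ but not in $S(Z_0)$.

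For (2), take $J=|X|+r\le q$. The seed has dimension $(j+c+1)Jr\le2n|X|^2$. We show that (c) holds even if a whole set $\{w_b\}\times Y_b$, $b>J$, is removed from $Z_1$. Choose $y'\in Y'$ with $v(y')\notin S(Y)$, and this time let $\Lambda$ contain $Y\cup\{y'\}$. For $a\le J$, the space $T(Z_0)+T(Z_0')$ contains $T_{w_a}\otimes S(Y\cup\{y'\})$ and $v(w_a)\otimes V_X$.

List the elements of $\Lambda$, repeating each element of $Y\cup\{y'\}$ consecutively $q+1-J$ times and each other element consecutively $q+1$ times. The list has length
\begin{equation*}
|X|(q+1)-J(r+1)=(K-1-J)r.
\end{equation*}
Deal it out cyclically to the $K-1-J$ remaining sets $Y_a$. No set receives an element twice, since $q+1\le K-1-J$. With this choice, the coefficient space of each $v(y)$ contains $K-1$ of the $v(w_a)$ and $q+1$ of the corresponding $T_{w_a}$. As $K-1+(q+1)j\ge|W|$, it equals $V_W$ by \eqref{E:mixed}. The condition is open, so (c) holds for general choices.
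\end{proof}

\begin{corollary}\label{C:pliant}
Let $G$ be an admissible simplex with $|G|\ge2nM^n$, and let $H,H'$ be short simplices. If $G\times H\times H'$ has dimension less than $n$, then it is pliant, with a seed of dimension $O(1)$.
\end{corollary}

\begin{proof}
If $I$ has length $M$ and halves $I_1,I_2$, then hyperplanes on which one coordinate is constant dissect $\De_j(I)$ into the sets $\De_i(I_1)\times\De_{j-i}(I_2)$, $0\le i\le j$. Doing this in both factors dissects $H\times H'$ into products of admissible simplices, each of which has a perfect set. One of these products has two one-dimensional factors, so it has a twin by Lemmas \ref{L:ell} and \ref{L:sheets}(1). By Lemma \ref{L:cut}, $H\times H'$ has a twin. Now apply Lemma \ref{L:sheets}(2), noting that $|H\times H'|\le M^n$.
\end{proof}

If $X$ is pliant, then $V_X$ is the direct sum of the seed $B_0=T(Z_0)$ and the spaces $T_z$, $z\in Z_1$. We call all these summands {\it blocks}, and those other than the seed {\it ordinary}. Let $\pi:V_X\to B_0$ be the projection. The next result says that there are twins whose two members look, in any one ordinary block, like two unrelated lines.

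\begin{proposition}\label{P:deg}
Let $X$ be pliant. There are invertible linear maps $g_\ep$ of $V_X$, an open ball $\Theta$, and subspaces $L(\theta),L'(\theta)$ of $V_X$, depending analytically on $\theta\in\Theta$, with the following properties.
\begin{enumerate}
\item For $\theta\in\Theta$ and small $\ep>0$, there are perfect sets $Z(\theta,\ep)$ and $Z'(\theta,\ep)$ carrying non-zero weights with equal sums. The signs of the weights do not depend on $\theta$ or $\ep$. As $\ep\to0$,
\begin{equation*}
g_\ep S(Z(\theta,\ep))\to L(\theta),\qquad g_\ep S(Z'(\theta,\ep))\to L'(\theta).
\end{equation*}
\item Each of $L(\theta)$ and $L'(\theta)$ is the direct sum of its intersections with the blocks.
\item In an ordinary block $B$ these intersections are lines. As $\theta$ varies, the pair of lines fills a set with non-empty interior in $\mathbb P(B)\times\mathbb P(B)$.
\item In the seed they are $\pi S(Y(\theta))$ and $\pi S(Y'(\theta))$, where each of $Y(\theta)$ and $Y'(\theta)$, taken separately, fills a set of $|Z_0|$-tuples with non-empty interior.
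\end{enumerate}
\end{proposition}

\begin{proof}
Let $c$ be the dimension of $X$. The parameter $\theta$ consists of a weighted set $(Y,\mu)$ near the weighted set $Z_0$, and of vectors $\xi_z\in\R^c$ near $0$, for $z\in Z_1$. We look for a weighted set $(Y',\mu')$ near $Z_0'$, vectors $\xi_z'$ and numbers $\eta_z$ such that
\begin{equation}\label{E:twin}
\ep\sum_{y\in Y}\mu_yv(y)+\sum_{z\in Z_1}v(z+\ep\xi_z)
=\ep\sum_{y\in Y'}\mu_y'v(y)+\sum_{z\in Z_1}(1+\ep\eta_z)v(z+\ep\xi_z').
\end{equation}
After moving the sums over $Z_1$ to one side and dividing by $\ep$, this equation is analytic at $\ep=0$, where it reads
\begin{equation}\label{E:twin0}
\sum_{y\in Y}\mu_yv(y)=\sum_{y\in Y'}\mu'_yv(y)+\sum_{z\in Z_1}\bigl(\eta_zv(z)+Dv(z)(\xi_z'-\xi_z)\bigr).
\end{equation}
At the central value of $\theta$, it is solved by $Z_0'$ with $\eta=0$ and $\xi'=0$. The Jacobian in the unknowns is invertible there, since $Z_0'\cup Z_1$ is perfect. Hence there is an analytic solution for small $\ep$ and for $\theta$ in a small ball $\Theta$. The two sides of \eqref{E:twin} define $Z(\theta,\ep)$ and $Z'(\theta,\ep)$. They are perfect because they are close to $Z_0\cup Z_1$ and $Z_0'\cup Z_1$.

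Let $g_\ep$ multiply $B_0$ by $\ep^{-3/2}$ and, for each $z\in Z_1$, fix $v(z)$ and multiply the $\partial_iv(z)$ by $\ep^{-1}$. Then
\begin{equation*}
g_\ep v(z+\ep\xi)=v(z)+Dv(z)\xi+O(\ep^{1/2}),\qquad
\ep^{3/2}g_\ep v(y)=\pi v(y)+O(\ep^{1/2}).
\end{equation*}
So (1) and (2) hold with
\begin{equation*}
L(\theta)=\pi S(Y)\oplus\bigoplus_{z\in Z_1}\R\bigl(v(z)+Dv(z)\xi_z\bigr),
\end{equation*}
and with $L'(\theta)$ defined in the same way from the solution $Y',\xi'$ of \eqref{E:twin0}.

In \eqref{E:twin0}, the quantities $(Y',\mu')$, $\eta_z$ and $\xi'_z-\xi_z$ depend only on $(Y,\mu)$. At the center of $\Theta$, their differentials are the components of the inclusion
\begin{equation*}
T(Z_0)\longrightarrow V_X=T(Z_0')\oplus\bigoplus_{z\in Z_1}T_z.
\end{equation*}
The component in $T(Z_0')$ is an isomorphism by (a), and this gives (4). The component in each $T_z$ is onto by (c). Since $\xi_z$ is a free parameter, $\theta\mapsto(\xi_z,\xi_z')$ is a submersion at the center, and this gives (3).
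\end{proof}

\section{Products of twins}

We now come to the heart of the argument. The covering of words by Hamming balls which appears in the proof is in the spirit of the use of codes for Segre varieties in \cite{CGG}.

\begin{theorem}\label{T:product}
Let $A=W\times X_1\times\dots\times X_t$ have dimension $n-1$. Suppose that $W$ is a product of simplices $\De_j(I)$ with $|I|\ge6$, that $4n$ divides $|W|$, and that each $X_i$ is pliant, with a seed of dimension $b_i$. Then $\be(A)\le|A|/(2n)+e$, where
\begin{equation*}
e=|W|\sum_{\substack{O\subseteq\{1,\dots,t\}\\ |O|\le2}}\ \prod_{i\in O}|X_i|\prod_{i\notin O}b_i.
\end{equation*}
\end{theorem}

\begin{proof}
If $t\le2$, then $e\ge|A|$, so assume $t\ge3$. Let $c_i$ be the dimension of $X_i$, and put
\begin{equation*}
\Omega=\prod_{i=1}^t\Z/(c_i+1)\Z,\qquad q=\frac{|W|}n,\qquad K=\frac q2\,|\Omega|.
\end{equation*}
Both $q$ and $K$ are even integers.

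\smallskip
{\it The family.} For $1\le a\le K$, choose a point $w_a$ for $W$, and parameters $\theta_{ai}$ for each $X_i$ as in Proposition \ref{P:deg}. Fix a small $\ep$, and form the two {\it pieces}
\begin{equation*}
P_a=\{w_a\}\times\prod_iZ(\theta_{ai},\ep),\qquad P_a'=\{w_a\}\times\prod_iZ'(\theta_{ai},\ep),
\end{equation*}
with the product weights. They have equal sums. Negate the weights of $P_a$ for half of the indices $a$, and those of $P_a'$ for the other half. The union of all the pieces is then a family with sum zero. It has
\begin{equation*}
2K\prod_i\frac{|X_i|}{c_i+1}=\frac{|A|}n
\end{equation*}
members, and exactly half of the weights are positive and half negative. We shall choose the parameters so that the image of its differential has codimension at most $e$. Adding at most $e$ general points with weight zero then makes the family regular, and the theorem follows.

\smallskip
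{\it Passage to blocks.} As in \eqref{E:sheet}, a piece $\{w\}\times\prod Z_i$ with perfect factors $Z_i$ contributes the space
\begin{equation}\label{E:piece}
T_w\otimes S_1\otimes\dots\otimes S_t+\sum_{i=1}^tv(w)\otimes S_1\otimes\dots\otimes V_{X_i}\otimes\dots\otimes S_t,
\end{equation}
where $S_i=S(Z_i)$. Apply the maps $g_\ep$ in the factors $X_i$ and let $\ep\to0$. The dimension of a sum of subspaces can only drop in the limit. So it suffices to bound the codimension after replacing $S_i$ by $L(\theta_{ai})$ for $P_a$, and by $L'(\theta_{ai})$ for $P_a'$.

By Proposition \ref{P:deg}(2), the resulting space is a direct sum over all tuples $(B_1,\dots,B_t)$, where $B_i$ is a block of $X_i$. Its summand in
\begin{equation}\label{E:block}
V_W\otimes B_1\otimes\dots\otimes B_t
\end{equation}
is the sum over all pieces of the spaces \eqref{E:piece}, in which $V_{X_i}$ is now replaced by $B_i$, and $S_i$ is the intersection of $L(\theta_{ai})$ or $L'(\theta_{ai})$ with $B_i$. Let $O$ be the set of $i$ for which $B_i$ is ordinary. The spaces \eqref{E:block} with $|O|\le2$ have total dimension at most $e$. We claim that, if $|O|\ge3$, the summand is all of \eqref{E:block} for some choice of the parameters. This is a condition that some minor, analytic on the connected parameter domain, be non-zero. The claim therefore gives one choice which works for all such tuples at once, and completes the proof.

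\smallskip
{\it Words.} Fix a tuple with $|O|\ge3$. Choose a basis of each $B_i$, and split it into $c_i+1$ classes of equal size, indexed by $\Z/(c_i+1)\Z$. For $i\in O$ the classes are single vectors. For $i\notin O$ we take a basis consisting of vectors $\pi v(y)$, so that each class comes from a tuple of points of the size occurring in Proposition \ref{P:deg}(4).

Assign to each $P_a$ a word $\om\in\Omega$, using each word $q/2$ times, and assign to $P_a'$ the word $\om+(1,\dots,1)$. Each word now belongs to exactly $q$ pieces. We would like $S_i$, for a piece with word $\om$, to be the span of the class $\om_i$. We make this specialization in two stages.

First consider the indices $i\in O$. The spanning condition is Zariski open in the lines $S_i$. By Proposition \ref{P:deg}(3), the lines belonging to $P_a$ and $P_a'$ range over a Zariski dense set of pairs, independently for different $a$ and $i$, and independently of the remaining parameters. So it is enough to prove the claim when all these lines are the prescribed coordinate lines. The problem then splits as a direct sum over the words $\ga\in\prod_{i\in O}\Z/(c_i+1)\Z$. By analyticity again, we may treat each $\ga$ separately, with its own choice of the remaining parameters.

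Fix $\ga$. By \eqref{E:piece}, a piece contributes to this summand only if its word, restricted to $O$, differs from $\ga$ in at most one place. The words of $P_a$ and $P_a'$ differ in every place, and $|O|\ge3$. Hence {\it at most one of $P_a$ and $P_a'$ contributes}. The contributing pieces therefore have independent points $w_a$, and by Proposition \ref{P:deg}(4) their tuples $Y$ or $Y'$ in the factors $i\notin O$ range independently over Zariski dense sets. So we may also specialize their spaces $S_i$, $i\notin O$, to the spans of the prescribed classes.

The summand now splits over the tensor products of basis vectors. Consider one such product, and let $\om\in\Omega$ record the classes of its factors. Its coefficient space in $V_W$ contains $T_{w_a}$ for the $q$ pieces with word $\om$, and $v(w_a)$ for the $q\sum_ic_i$ pieces whose word differs from $\om$ in exactly one place. The indices $a$ involved are distinct. If $j$ is the dimension of $W$, then
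\begin{equation*}
q(j+1)+q\sum_ic_i=qn=|W|.
\end{equation*}
By \eqref{E:mixed}, the coefficient space is all of $V_W$ for general $w_a$. This proves the claim.
\end{proof}

\section{Dissecting the simplex}

It remains to cut $\De$ into a small number of products. The dissection is a lattice version of Hadwiger's dissection of a simplex into products of simplices \cite{H}.

\begin{lemma}\label{L:dissect}
Let $n\ge4$, $d\ge M$ and $h\ge2$, and put $R=\lceil(n-2)/h\rceil$. Then $\De$ can be dissected into $O(d^{2R+1})$ sets, each of which either has size $O(1)$ or, after a permutation of coordinates, satisfies the hypotheses of Theorem \ref{T:product} with
\begin{equation*}
|W|=O(1),\qquad b_i=O(1),\qquad |X_i|=O(d^{h-2}).
\end{equation*}
\end{lemma}

\begin{proof}
Partition $[0,d]$ into consecutive intervals $I_0,I_1,I_2,\dots$, where $M\le|I_0|<2M$ and all the others have length $M$.

Suppose $J$ is a union of consecutive intervals other than $I_0$, and $1\le k\le j$. We can dissect $\De_j(J)$ first according to the interval $I$ which contains $u_k$, and then according to whether each other coordinate lies below, in, or above $I$. Only hyperplanes on which one coordinate is constant are needed. This gives $O(d)$ sets of the form
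\begin{equation}\label{E:mark}
\De_{j_1}(J_-)\times\De_{j_2}(I)\times\De_{j_3}(J_+),\qquad j_1<k\le j_1+j_2,
\end{equation}
where $J_-$ and $J_+$ are the parts of $J$ below and above $I$. The middle factor is short, and the outer ones are admissible when present. We call this operation {\it marking the $k$-th coordinate}. We always apply it to the last factor $\De_{j_3}(J_+)$ produced by the previous operation.

Begin by dissecting $\De$ into the $n$ sets $\De_i(I_0)\times\De_{n-1-i}([0,d]\setminus I_0)$. The one with $i=n-1$ has size $O(1)$. In each of the others, mark the first coordinate of the second factor. This splits off a short simplex $H_0$ and leaves at most $n-2$ coordinates.

Now proceed in rounds, as long as coordinates remain. In each round, mark the first remaining coordinate, splitting off a short simplex $H$. If any coordinates are still left, mark the $(h-1)$-st of them, or the last if there are fewer. This splits off an admissible simplex $G$ of dimension at most $h-2$, possibly absent, and a short simplex $H'$. Every round but the last uses up at least $h$ coordinates. So there are at most $R$ rounds and $2R+1$ markings, and we obtain $O(d^{2R+1})$ sets.

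In any one of these sets, take the $X_i$ to be the products $G\times H\times H'$ from those rounds in which $G$ is present and $|G|\ge2nM^n$. They are pliant with seeds of dimension $O(1)$ by Corollary \ref{C:pliant}, and they have size $O(d^{h-2})$. Let $W$ be the product of all the other factors. Each of these has bounded size and an interval of length at least $M$. One of them is $H_0$, so $4n$ divides $|W|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
By Lemma \ref{L:zero}, it suffices to bound $\be(\De)$. If $n\le3$ or $d<M$, the bound $\be(\De)\le N$ is enough. Otherwise apply Lemma \ref{L:dissect} with $h=\lceil\sqrt{n-2}\,\rceil$. By Theorem \ref{T:product}, each set $A$ in the dissection satisfies
\begin{equation*}
\be(A)\le\frac{|A|}{2n}+O(d^{2h-4}).
\end{equation*}
Lemma \ref{L:cut} then gives
\begin{equation*}
\be(\De)\le\frac N{2n}+O(d^{2h+2R-3}).
\end{equation*}
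Finally,
\begin{equation*}
h+R<h+\frac{n-2}h+1=2\sqrt{n-2}+\frac{(h-\sqrt{n-2})^2}h+1<2\sqrt n+\frac32,
\end{equation*}
so $2h+2R-3<4\sqrt n$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{C:rank} and \ref{C:sig}]
By the count of constants, the forms of rank less than $N/n$ lie in a hypersurface, over $\R$ as well as over $\mathbb C$. Together with Theorem \ref{T:main}, this gives Corollary \ref{C:rank}.

Now let $d$ be even, and let $p$ lie outside this hypersurface. Collecting proportional terms in Theorem \ref{T:main}(1) increases neither the number of positive terms nor the number of negative terms. Hence $p$ has a signature $(a,b)$ with $a,b\le k$. Since $a+b\ge N/n$, both entries are $N/(2n)+O(d^{4\sqrt n})$. If $p\in Q_{n,d}$, then $p$ also has a signature $(w,0)$, and $w\ge N/n$. For $n\ge18$ and large $d$ we have $k<N/n$, so the two signatures are different.
\end{proof}

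\section{Conjectures and Open Questions}

The exponent $4\sqrt n$ balances two losses. With $t$ pliant factors, there are about $d^{2t}$ sets in the dissection, and each of them wastes about $d^{2n/t}$ terms. Neither loss seems to be intrinsic to the problem, and we expect much more to be true.

\begin{conjecture}
For each sufficiently large $n$, the maximal real length and the maximal complex rank of forms of degree $d$ in $n$ variables are $N/n+O(1)$ as $d\to\infty$.
\end{conjecture}

This would imply that the number of typical real lengths is bounded in terms of $n$, in contrast to the binary case \cite{B}. What is the least $n$ for which it holds? Is there a version of Theorem \ref{T:main} which is uniform in $n$ and $d$? Our construction produces equally many terms of each sign. Which other pairs $(a,b)$ dominate a badge of every form in $F_{n,d}$? Does almost every form, and not only almost every form in $Q_{n,d}$, have more than one signature when $n$ and $d$ are large?

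\end{document}
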